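\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{clm}[thm]{Claim}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cEnd}{\mathcal{E}nd}
\newcommand{\cExt}{\mathcal{E}xt}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\DeclareMathOperator{\Cok}{Cok}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\GL}{GL}
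\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\SD}{SD}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Strange duality on an arbitrary surface]
{Elementary transforms and Le Potier's strange duality\\ on an arbitrary surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be any nonsingular complex projective surface and $L$ an effective line bundle on it. We determine the sections of the Donaldson line bundle attached to $L$ on the moduli scheme of stable sheaves of fixed slope, when the rank and then $c_2$ are sufficiently large. They are dual to theta functions on the moduli scheme $N$ of one-dimensional sheaves with determinant $L$, as Le Potier's strange duality predicts. The surface may be of general type, and $N$ may be reducible or non-reduced. The proof reconstructs $N$ from these spaces of sections by means of elementary transforms.
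\end{abstract}

\maketitle

\section*{Introduction}

Let $(X,H)$ be a polarized nonsingular projective surface over $\CC$. A line bundle $L$ on $X$ gives a determinant line bundle $\cL$ on the moduli scheme of $H$-stable sheaves, whose top self-intersection is the value at $L$ of the Donaldson polynomial \cite{Li}. Yamada \cite{Ya} used elementary transforms to compare these line bundles for different $H$, aiming at an algebraic explanation of why the polynomial does not depend on $H$ when $p_g>0$. In this article we study the space of sections of $\cL$ itself. We describe it in terms of sheaves on the curves of $|L|$, with no reference to $H$.

Fix a vector bundle $E_*$ of rank $\rho\geq1$ and determinant $D$. Let $M_H(k,n)$ be the moduli scheme of $\mu$-stable torsion-free sheaves $E$ with
\begin{equation}\label{eq:type}
\rk E=k\rho,\qquad \det E\simeq D^{k},\qquad \chi(E)=k\chi(E_*)-n .
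\end{equation}
Fix also a nontrivial line bundle $L$ with $|L|\neq\emptyset$, and an integer $\chi$ with $\rho\chi+D\cdot L=0$. We call a one-dimensional sheaf $F$ \emph{semistable} if $\chi(F\otimes E_*)=0$ and $\chi(F'\otimes E_*)\leq0$ for all $F'\subset F$. Let $N$ be the moduli scheme of semistable sheaves with determinant $L$ and Euler characteristic $\chi$, and let $\pi:N\to|L|$ send a sheaf to its Fitting support. We put $\Theta=\det\RG(F\otimes E_*)^{-1}$ and $\Theta^k(n)=\Theta^k\otimes\pi^*\cO(n)$. In the classical case $E_*=\cO_X$, the sheaves $E$ have rank $k$, $c_1=0$ and $c_2=n$, and $N$ is Simpson's moduli scheme for $\chi=0$.

The locus where $H^0(E\otimes F)\neq0$ is cut out by a section $\theta$ of $\cL\boxtimes\Theta^k(n)$. It defines Le Potier's \emph{strange duality map}
\[
\SD: H^0(M_H(k,n),\cL)^{\vee}\longrightarrow H^0(N,\Theta^k(n)).
\]

The article proceeds as follows. Section \ref{s:back} collects what we need about the moduli and about $\theta$. In Section \ref{s:point} we restrict sections of $\cL$ to elementary transforms $\Ker(E\to\cO_x)$. We find that for $n\gg0$ the source of $\SD$ is $H^0(\cS_k(n))$, for a coherent sheaf $\cS_k$ on $|L|$, and that these sheaves form a graded algebra $\cS$. In Section \ref{s:curve} we show that the fiber of $\cS_k$ at a curve $C$ is controlled by the restrictions $E|_C$. This allows us in Section \ref{s:two} to work with sheaves having a two-term resolution, and to prove that $\cS$ is finitely generated. In Sections \ref{s:mor} and \ref{s:iso} we construct one-dimensional sheaves from points of $\Proj\cS$, and obtain the following.

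\begin{thm}\label{thm:main}
Let $X$, $H$, $E_*$, $L$ and $\chi$ be as above.
\begin{enumerate}
\item There is an integer $k_0$, and for each $k\geq k_0$ an integer $n_0(k)$, such that $\SD$ is an isomorphism for all $n\geq n_0(k)$.
\item The maps $\SD$ induce an isomorphism $N\simeq\Proj\cS$ of schemes over $|L|$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
For $k\gg0$ and then $n\gg0$ we have
\[h^0(M_H(k,n),\cL)=\chi(N,\Theta^k(n)).\]
In this range $\cL$ has a nonzero section if and only if $N\neq\emptyset$. The sections $\theta(\,\cdot\,,F)$, for closed points $F$ of $N$, span $H^0(M_H(k,n),\cL)$ if and only if $N$ is reduced.
\end{cor}

Let us comment on the hypotheses. Nothing is assumed about $K_X$ or $q(X)$, nor about the positivity of $L$ or the singularities of its members. Any slope is allowed, since $E_*$ is arbitrary. For $n\gg0$ the complement of $M_H(k,n)$ in the normal Gieseker--Maruyama compactification has codimension at least two, so the sections may equally be taken there. On the other hand the theorem is asymptotic. The bounds $k_0$ and $n_0(k)$ are not made explicit, and we do not treat small rank or the duality between two moduli of positive rank.

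We now turn to earlier work. The dependence of Donaldson polynomials on $H$ was settled algebraically by Mochizuki \cite{Mo}. The (virtual) Euler characteristics of $\cL$ are the $K$-theoretic Donaldson invariants, studied in \cite{GNY,GY,GKW}. Strange duality for curves is a theorem of Belkale \cite{Be} and Marian--Oprea \cite{MO1}. For surfaces the question was raised by Le Potier \cite{LP}; see the survey \cite{MO2}, which includes the case of two Hilbert schemes of points. In higher rank, cases have been proved on rational surfaces \cite{Da,Ab,GY,Yu1,Yu2}, on $K3$ and abelian surfaces \cite{MO3,MO4}, and on elliptic surfaces \cite{Ma}. These proofs rely on the special geometry of the surface. We know of no earlier result with sheaves of rank at least two on a surface of general type.

Two of our tools have appeared in this problem before. Abe \cite{Ab} used sheaves with one singular point to argue by induction on $c_2$ on rational surfaces. Yuan \cite{Yu2} applied the Derksen--Weyman reciprocity for quivers on $\PP^2$. The use of Kronecker modules to produce theta functions is due to \'Alvarez-C\'onsul and King \cite{AK}, and Section \ref{s:curve} is modeled on the Ward identities for conformal blocks \cite{TUY}. On a general surface the sheaves described by such linear data fill only a small part of $M_H(k,n)$. The point of the present article is that this part still detects all sections of $\cL$, and that one can recover $N$ from it with its scheme structure.

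\begin{notation}
\begin{enumerate}
\item Schemes and stacks are over $\CC$, and $K=K_X$. We often omit $\otimes$ in front of a line bundle. A subscript $0$ on $\cEnd$, $\Hom$ or $\Ext$ means the trace-free part, and $\g_E=\cEnd_0(E)$. We write $r=k\rho$ and always take $k\geq3$.
\item $f$ denotes a section of $L$, or the universal section on $X\times|L|$. Determinant lines are graded, which fixes the signs when summands are reordered.
\end{enumerate}
\end{notation}

\section{Background on moduli and theta sections}\label{s:back}

Tensoring $E$ and $E_*$ by a line bundle, and $F$ by its inverse, does not affect the problem. So we assume that $D$ is ample, and let $\cO_X(1)$ be a very ample power of $D$. Our semistability of $F$ is then Simpson's \cite{Si} with respect to $\cO_X(1)$. The Fitting support gives a morphism from Simpson's moduli scheme to $\Hilb(X)$, and $N$ is the scheme-theoretic inverse image of $|L|$. We write $\cN$ for the corresponding stack. The line bundle $\Theta$ descends to $N$, because $\chi(F'\otimes E_*)=0$ for every stable factor $F'$.

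For $b\geq0$, let $\cM(k,n)$ be the stack of torsion-free sheaves $E$ satisfying \eqref{eq:type} and $\mu_{\max}(E)\leq\mu(E)+b$, together with an isomorphism $\det E\simeq D^k$. Slopes are taken with respect to $H$. We call $E$ \emph{good} if it is $\mu$-stable and locally free, and $H^0(\g_EKL)=0$. Since $L$ is effective, a good sheaf has $H^2(\g_E)=0$.

\begin{lem}\label{lem:irr}
Fix $k$ and $b$. For $n\gg0$ the stack $\cM(k,n)$ is irreducible and normal, and its general member is good. The codimension of the locus of sheaves that are not $\mu$-stable tends to infinity with $n$.
\end{lem}

\begin{proof}
By Gieseker--Li \cite{GL} and O'Grady \cite{OG} (see \cite[Chapter 9]{HL}), for $n\gg0$ the $\mu$-stable locus is irreducible, normal and of the expected dimension, and its general member is locally free.

Any other $E$ has a filtration with torsion-free $\mu$-semistable factors $G_1,\dots,G_l$, $l\geq2$, of bounded slopes. The dimensions of $\Hom(G_i,G_j)$ and $\Ext^2(G_i,G_j)$ are bounded independently of $n$, by the Le Potier--Simpson estimate \cite[Theorem 3.3.1]{HL}. So these $E$ form a locus of dimension at most $-\sum_{i\leq j}\chi(G_j,G_i)+O(1)$. This falls short of the expected dimension $\chi(\cO_X)-\chi(E,E)$ by
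\[
\sum_{i<j}r_ir_j\bigl(\Delta_i+\Delta_j-\tfrac12\xi_{ij}^2+\tfrac12\xi_{ij}\cdot K\bigr)+O(1).
\]
Here $r_i=\rk G_i$, $\xi_{ij}=c_1(G_j)/r_j-c_1(G_i)/r_i$, and $\Delta_i\geq0$ is the normalized discriminant. By the Hodge index theorem $\xi_{ij}^2$ is bounded above. Up to a constant, $n$ is a positive linear combination of the $\Delta_i$ and the $-\xi_{ij}^2$. Hence $\xi_{ij}\cdot K=O(\sqrt n)$, and the sum grows at least linearly in $n$. The stack is locally cut out by $\dim\Ext^2(E,E)_0$ equations in $\Ext^1(E,E)_0$. Thus the stable locus is dense, the stack is a local complete intersection, and it is normal by Serre's criterion.

Finally, let $E'\subset E$ be the kernel of general quotients of length one at many general points. A non-scalar endomorphism does not preserve a general hyperplane, so
\begin{equation}\label{eq:Art}
\Hom(E',E'KL)_0=0,
\end{equation}
as in \cite{Ar}. This condition is open, so it holds for the general member.
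\end{proof}

For perfect complexes $E$ and $F$, or families of them, put
\[\lambda(E,F)=\det\RG(X,E\otimes^{\mathbf L}F)^{-1}.\]
Choose $x_0\in X$ and an integer $j_0$ such that $w=[\cO_X]-[L^{-1}]+j_0[\cO_{x_0}]$ has Euler characteristic $\chi$. The Donaldson line bundle has fiber $\cL_E=\lambda(E,w)$. Another choice of $x_0$ changes it only by a constant line. Scalars act trivially on $\cL_E$. So $\cL$ descends to $M_H(k,n)$, and the value of a section at $E$ does not depend on the isomorphism $\det E\simeq D^k$. By Lemma \ref{lem:irr}, for $n\gg0$ we have $H^0(\cM(k,n),\cO)=\CC$, and
\[
V(k,n):=H^0(M_H(k,n),\cL)=H^0(\cM(k,n),\cL)
\]
is finite-dimensional. We may therefore enlarge $b$ whenever convenient, at the cost of enlarging $n$.

Let $E$ be in $\cM(k,n)$ and $F$ in $\cN$. Then $E\otimes^{\mathbf L}F$ is a one-dimensional sheaf of Euler characteristic zero, so $\lambda(E,F)$ has a canonical section $\theta(E,F)$. If $E$ is locally free at $x$ and $E'=\Ker(E\twoheadrightarrow\cO_x)$, then
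\begin{equation}\label{eq:hecke}
\begin{gathered}
\cL_{E'}=\cL_E\otimes L_x,\qquad \lambda(E',F)=\lambda(E,F)\otimes(\det F)_x,\\
\theta(E',F)=\theta(E,F)\,f(x).
\end{gathered}
\end{equation}
Here $f$ is the canonical section of $\det F$, and on $X\times\cN$ we have $\det F=L\boxtimes\pi^*\cO(1)$.

Since $\cN$ need not be reduced, we verify the following without the see-saw principle.

\begin{lem}\label{lem:split}
For $n\gg0$ there are isomorphisms $\lambda(E,F)\simeq\cL\boxtimes\Theta^k(n)$ on $\cM(k,n)\times\cN$, compatible with \eqref{eq:hecke} and with direct sums of the sheaves $E$.
\end{lem}

\begin{proof}
Take $m\gg0$, and let $\mathbb V\to\cM(k,n)$ be the vector bundle of homomorphisms $\cO(-m)^{r-1}\to E$. Let $\mathbb V^\circ$ be the open part where the rank drops only at finitely many points. Its complement has codimension at least two in each fiber. Indeed, the homomorphisms that drop rank somewhere on a fixed general hyperplane section form an irreducible hypersurface, and two such curves give different hypersurfaces.

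On $\mathbb V^\circ$ the cokernel is a fixed line bundle tensored with $I_Z$, where $Z$ is finite and flat over $\mathbb V^\circ$. As $F$ has rank zero, $\lambda(E,F)$ is the product of a line bundle from $\cN$ and the norm of $\det F|_Z$. The same holds with $w$ in place of $F$. Hence $\lambda(E,F)\simeq\cL\boxtimes\Theta'$ on $\mathbb V^\circ\times\cN$, for some line bundle $\Theta'$ on $\cN$. This isomorphism extends to $\mathbb V\times\cN$, and we restrict it to the zero section.

Now consider the subsheaves of $E_*^{\oplus k}$ obtained by elementary transforms at $n$ distinct points. On this family \eqref{eq:hecke} gives an isomorphism $\lambda(E,F)\simeq\cL\boxtimes\Theta^k(n)$. Both its parameter space and $\cM(k,n)$ have only constant functions. So $\Theta'\simeq\Theta^k(n)$, and exactly one isomorphism on $\cM(k,n)\times\cN$ extends the given one. The stacks parametrizing elementary transforms and direct sums also have only constant functions. The two compatibilities can thus be checked on such subsheaves, where they are clear.
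\end{proof}

Next we recall the description of semi-invariants of a bipartite quiver. Let $H_{ij}$ be finitely many vector spaces of finite dimension, and suppose that $\sum m_i\beta_i=\sum m'_j\beta'_j$. Two elements
\[
\phi\in\bigoplus_{i,j}\Hom(\CC^{m_i},\CC^{m'_j})\otimes H_{ij},\qquad
W\in\bigoplus_{i,j}\Hom(\CC^{\beta_i},\CC^{\beta'_j})\otimes H_{ij}^\vee
\]
contract to a square matrix $W(\phi)$. A polynomial in $W$ has \emph{weight} $(m,m')$ if replacing $W_{ij}$ by $g_jW_{ij}h_i$ multiplies it by $\prod(\det g_j)^{m'_j}\prod(\det h_i)^{m_i}$. Polynomials in $\phi$ of weight $(\beta,\beta')$ are defined in the same way.

\begin{fact}[\cite{DW,DZ,SV}]\label{fact:DW}
The functions $W\mapsto\det W(\phi)$ span the polynomials of weight $(m,m')$. Symmetrically, the functions $\phi\mapsto\det W(\phi)$ span those of weight $(\beta,\beta')$.

Consequently, let $d(\phi)$ be a polynomial of weight $(\beta,\beta')$ with values in a vector space $A$. Then there is a unique linear map $\tau$ from the polynomials in $W$ of weight $(m,m')$ to $A$ such that $\tau(\det W(\phi))=d(\phi)$ for all $\phi$.
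\end{fact}

\begin{lem}\label{lem:enough}
Let $F$ be a point of $\cN$. Consider the integers $k\geq3$ for which there is a vector bundle $E$ of rank $k\rho$ and determinant $D^k$ with $H^*(E\otimes F)=0$. They form a nonempty set with greatest common divisor one.
\end{lem}

\begin{proof}
Let $D^c$ be very ample, and take $m'\gg m\gg0$. By the main theorem of \cite{AK}, the Kronecker module
\[H^0(FD^{cm})\otimes H^0(D^{c(m'-m)})\to H^0(FD^{cm'})\]
is semistable. Its dimension vector is proportional to $(\rho cm-1,\rho cm'-1)$. The weight $(u,u')=(\rho cm'-1,\rho cm-1)$ is trivial on the stabilizers of polystable modules. So it defines an ample line bundle on the moduli of Kronecker modules \cite{Ki}, and all large powers of this line bundle are globally generated.

By Fact \ref{fact:DW}, for every $j\gg0$ a general homomorphism $(D^{cm})^{\oplus ju}\to(D^{cm'})^{\oplus ju'}$ thus becomes bijective on applying $H^0(F\otimes\,\cdot\,)$. Such a homomorphism is surjective, and its kernel $E$ is as required, with $k=jc(m'-m)$. Now vary $j$, $m'$ and $c$.
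\end{proof}

\section{Restriction to sheaves with one singular point}\label{s:point}

Let $E$ be a good sheaf, $\g=\g_E$, and $p:\PP=\PP(E)\to X$ the bundle of one-dimensional quotients, with relative tangent bundle $T_p$. A point $y\in\PP$ over $x$ gives a sheaf $E'=\Ker(E\to\cO_x)$. Putting $\g'=\cEnd_0(E')$, we have an exact sequence
\begin{equation}\label{eq:gprime}
0\longrightarrow\g'\longrightarrow\g\longrightarrow T_{p,y}\otimes\cO_x\longrightarrow0 .
\end{equation}
The space $H^1(\g')$ parametrizes the first-order deformations of the pair $(E,y)$ with $x$ fixed, and $T_y\PP=\Hom(E',\cO_x)$.

\begin{lem}\label{lem:conormal}
Let $B$ be $\cO_X$ or $L$.
\begin{enumerate}
\item $T_y\PP\otimes B_x^{-1}$ injects into $\Ext^1(E',E'B^{-1})_0$. Its annihilator under Serre duality is $H^1(\g'KB)\subset\Ext^1(E',E'KB)_0$.
\item These annihilators form a vector bundle $\mathcal C_B$ on $\PP$, with an exact sequence
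\[
0\longrightarrow T_p\otimes p^*(KB)\longrightarrow\mathcal C_B\longrightarrow H^1(\g KB)\otimes\cO_\PP\longrightarrow0 .
\]
No nonzero element of $H^1(\g KB)$ lifts to a section of $\mathcal C_B$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The map is injective because $\Hom(E',E'B^{-1})=\Hom(E',EB^{-1})$, both being $\CC$ or both zero. Its image is trace-free, since $H^1(B^{-1})$ has no classes supported at $x$. A class in $H^1(\g'KB)$ is locally trivial. Hence its composite with any $E'\to\cO_x$ vanishes in $\Ext^1(E',\cO_xKB)=H^0(\cExt^1(E',\cO_xKB))$, and the two subspaces are orthogonal.

Locally $E'\simeq I_x\oplus\cO^{r-1}$, so $\cExt^1(E',E')\simeq\cO_x^{\oplus(r+1)}$. Therefore $H^1(\g'KB)$ has codimension at most $r+1=\dim\PP$, and it is the whole annihilator.

(2) We have $H^0(\g KB)=H^2(\g KB)=0$. The sequence is obtained by pushing the universal form of \eqref{eq:gprime}, tensored with $KB$, from $\PP\times X$ to $\PP$. Its connecting map $H^1(X,\g KB)\to H^1(\PP,T_p\otimes p^*(KB))$ is, up to sign, induced by $p^*\g\to T_p$. It is bijective because $\mathbf Rp_*T_p=\g$.
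\end{proof}

For a vector bundle $E$, let $\Fl(E)\to X$ be the bundle of lines in $\g_E$ spanned by nilpotent endomorphisms of rank one. Equivalently, it is the bundle of lines in $T_p^\vee$ over $\PP(E)$. Write $\cO_{\Fl}(-1)$ for the tautological line, and $\g_E^{(j)}$ for the direct image on $X$ of $\cO_{\Fl}(j)$. Thus $\g_E^{(j)}=p_*\Sym^jT_p$.

\begin{lem}\label{lem:nagata}
There is an integer $n_1$ such that, for all $n\geq n_1$ and $j\geq1$, a general $E\in\cM(k,n)$ satisfies $H^0(\g_E^{(j)}K^jL)=0$.
\end{lem}

\begin{proof}
Fix a good sheaf $E_1\in\cM(k,n')$. On $\Fl=\Fl(E_1)$ put $A=\cO_{\Fl}(1)\otimes KL$. We begin with a specialization argument in the style of Nagata.

\begin{clm}\label{clm:points}
For every $l\gg0$ there are points $\nu_1,\dots,\nu_l\in\Fl$, lying over distinct points $x_i\in X$, with the following property. For no $j\geq1$ does a nonzero section of $A^j$ have multiplicity at least $j$ at every $\nu_i$.
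\end{clm}

Choose a very ample $B$ with $BA^{-1}$ ample, and a nonsingular curve $\Gamma\subset\Fl$ that is a complete intersection of members of $|B|$. It is not contained in a fiber over $X$. Take $l>A\cdot\Gamma$ points on $\Gamma$ with distinct images. Suppose that a section as in the claim vanishes along $\Gamma$ to order exactly $e\geq0$. Its leading term gives a nonzero section of $A^jB^{-e}|_\Gamma$ vanishing to order at least $j-e$ at each $\nu_i$. Thus
\[jA\cdot\Gamma\geq eB\cdot\Gamma+l\max(j-e,0).\]
This is impossible, because $B\cdot\Gamma$ and $l$ are positive and larger than $A\cdot\Gamma$. The claim follows.

Choose coordinates $u,v$ at $x_i$. Over $\CC[[u,v,t]]$ let $G$ be the cokernel of $(u,v,t):\cO\to\cO^3$. It is free off the closed point, and $G|_{t=0}=I_{x_i}e_1\oplus\cO e_2$. Choose a frame $e_1,\dots,e_r$ of $E_1$ at $x_i$ such that $\nu_i$ is spanned by the matrix sending $e_1$ to $e_2$ and the other basis vectors to zero. Let $E'\subset E_1$ be the subsheaf given at each $x_i$ by $I_{x_i}e_1\oplus\bigoplus_{h\geq2}\cO e_h$.

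We have $\Ext^2(E',E')_0=0$ and $H^2(\cEnd_0(E'))=0$. So the deformation functor of $E'$ with fixed determinant is smooth over the product of its local deformation functors. Hence there is a deformation $\mathcal E$ of $E'$ over $\CC[[t]]$ whose completion at each $x_i$ is $G\oplus\cO^{r-2}$. Its generic fiber is locally free and lies in $\cM(k,n'+l)$. By semicontinuity it is enough to prove the vanishing for this fiber.

Suppose the vanishing fails. After scaling by a power of $t$, we get a section of $\g_{\mathcal E}^{(j)}K^jL$ off the points $(x_i,0)$ whose restriction to $t=0$ is nonzero. That restriction extends to a section $s_0$ of $\g_{E_1}^{(j)}K^jL$ on $X$. We estimate its multiplicity at $\nu_i$.

Decompose $\g^{(j)}$ under the group $\mathrm{SL}_2$ acting on $e_1,e_2$. On the punctured spectrum at $(x_i,0)$, the bundle $\g_{\mathcal E}^{(j)}$ becomes a direct sum of sheaves $\Sym^aG$. These have free resolutions
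\[0\to\Sym^{a-1}\cO^3\to\Sym^a\cO^3\to\Sym^aG\to0,\]
so they have depth at least two. Our section therefore extends to $\bigoplus\Sym^aG$, and the coefficient of $e_1^{c}e_2^{a-c}$ in $s_0$ lies in $I_{x_i}^c$. Since $c\geq2c-a$, the component of $s_0$ of weight $\omega\geq0$ for $\operatorname{diag}(1,-1,0,\dots,0)$ vanishes to order at least $\omega$ at $x_i$.

On the fiber of $\Fl$, a generator of $\cO_{\Fl}(j)$ at $\nu_i$ has weight $2j$, and local coordinates at $\nu_i$ have weights $-1$ and $-2$. So an element of $\g^{(j)}$ of weight $\omega$ vanishes at $\nu_i$ to order at least $j-\omega/2$. Altogether the component of weight $\omega$ has multiplicity at least
\[\max(\omega,0)+j-\omega/2\geq j\]
at $\nu_i$. Multiplying $s_0$ by a nonzero section of $L^{j-1}$, we contradict Claim \ref{clm:points}.
\end{proof}

By \eqref{eq:hecke}, evaluation on elementary transforms defines, for $n\gg0$, a linear map
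\[
\partial:V(k,n+1)\longrightarrow V(k,n)\otimes H^0(L),\qquad(\partial s)(E,x)=s(\Ker(E\to\cO_x)).
\]
Indeed, the right side is constant along $\PP(E_x)$. It is defined where $E$ is locally free at $x$, that is, outside codimension two in the normal stack $\cM(k,n)\times X$.

\begin{prop}\label{prop:inj}
For $n\gg0$ the map $\partial$ is injective.
\end{prop}

\begin{proof}
The elementary transforms of good sheaves form an irreducible, smooth, locally closed substack $\Sigma$ of the smooth locus of $\cM(k,n+1)$. Its tangent space at $E'$ is $T_y\PP+H^1(\g')$. By Lemma \ref{lem:conormal} with $B=\cO_X$, its conormal bundle restricts to $T_p\otimes p^*K$ on $\PP(E)$.

If $s\neq0$ and $\partial s=0$, then $s$ vanishes along $\Sigma$ to some finite order $j\geq1$. For general $E$, its leading term is a nonzero element of
\[H^0(\PP(E),\Sym^j(T_p\otimes p^*K)\otimes p^*L)=H^0(\g_E^{(j)}K^jL).\]
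This contradicts Lemma \ref{lem:nagata}.
\end{proof}

Elementary transforms at distinct points commute. So the transposes of $\partial$ make $\bigoplus_{n\gg0}V(k,n)^\vee$ a graded module over $\Sym H^0(L)^\vee$. It is finitely generated by Proposition \ref{prop:inj}. Let $\cS_k$ be the associated coherent sheaf on $|L|$. Then
\begin{equation}\label{eq:serre}
V(k,n)^\vee=H^0(|L|,\cS_k(n))\qquad(n\gg0).
\end{equation}
Restriction of sections to direct sums commutes with $\partial$. Its transpose makes
\[\cS=\cO_{|L|}\oplus\bigoplus_{k\geq3}\cS_k\]
a commutative graded algebra. By Lemma \ref{lem:split}, the maps $\SD$ come from a homomorphism of algebras
\[\sigma:\cS\longrightarrow\bigoplus_k\pi_*\Theta^k.\]

Let $E$ be a flat family of torsion-free sheaves satisfying \eqref{eq:type}, over a variety $T$. We define a section $\delta(E)$ of $\cL_E\boxtimes\cS_k(n)$ on $T\times|L|$. If $n$ is large compared with the instability of the family, $\delta(E)$ is evaluation at $E$. In general we work locally on $T\times|L|$. We apply elementary transforms at many points $x_i$ with $f(x_i)\neq0$, evaluate at the resulting family, and divide by $\prod f(x_i)$. By the definition of the module structure this does not depend on the choices, and the local sections glue. We have
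\begin{equation}\label{eq:delta}
\delta(E_1\oplus E_2)=\delta(E_1)\delta(E_2),\qquad\sigma(\delta(E))=\theta(E,\,\cdot\,).
\end{equation}
If $E$ is a vector bundle and $E'\subset E$ has finite colength, then
\begin{equation}\label{eq:deltaf}
\delta(E')=\delta(E)\prod_xf(x)^{\operatorname{length}_x(E/E')}.
\end{equation}
This holds by definition when all the lengths are at most one. It follows in general because the Quot-scheme of quotients of $E$ of given finite length is irreducible \cite{EL}.

\section{The fiber of $\cS_k$ at a curve $C$}\label{s:curve}

Fix a nonzero $f\in H^0(L)$ with zero scheme $C$, which may be reducible and non-reduced. A linear form on the fiber of $\cS_k$ at $C$ is the same as a sequence $s=(s_n)_{n\gg0}$ with
\begin{equation}\label{eq:eigen}
s_n\in V(k,n),\qquad\partial s_{n+1}=s_n\otimes f .
\end{equation}
We shall show that locally $s_n$ depends only on $E|_C$.

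We may take $x_0\in C$. For torsion-free $E$ the sheaf $E|_C$ is a perfect complex on $C$, and
\[
\cL_E=\det\RG(C,E|_C)^{-1}\otimes\det(E|_C)_{x_0}^{-j_0}.
\]
In these terms, \eqref{eq:eigen} says that $s_{n+1}(E')=s_n(E)$ for an elementary transform $E'$ at a point off $C$.

Let $\xi\in\Ext^1(E,EL^{-1})_0$. The extension $f\xi\in\Ext^1(E,E)_0$ is a push-out along $f:EL^{-1}\to E$, so its restriction to $C$ is canonically split. Thus $\xi$ gives a first-order deformation of $E$ trivialized along $C$, and $\cL$ is trivialized over this deformation. Differentiating $s_n$, we obtain
\[
\nabla s_n(E)\in\Ext^1(E,EL^{-1})_0^\vee\otimes\cL_E=\Ext^1(E,EKL)_0\otimes\cL_E .
\]

\begin{prop}\label{prop:ward}
If $s$ satisfies \eqref{eq:eigen} and $E$ is good, then $\nabla s_n(E)=0$.
\end{prop}

\begin{proof}
Fix a basis of $\cL_E$, and use the notation of Lemma \ref{lem:conormal} with $B=L$. The groups $\Ext^i(E',E'L^{-1})_0$ vanish for $i\neq1$. So the spaces $\Ext^1(E',E'KL)_0$ form a vector bundle $\mathcal T$ on $\PP$, and $\nabla s_{n+1}$ is a section of $\mathcal T\otimes p^*L$.

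This section vanishes on the scheme $p^{-1}(C)$. To see this, note that the local $\cExt^1$ of the universal $E'$ with itself is an $\cO$-module on the graph of $p$, so $f$ acts on it through $p^*f$. Over $p^{-1}(C)$ the deformations $f\xi$ are therefore locally trivial, and they come from $H^1(\g')$. They are thus elementary transforms, at an unmoved point $x$ of $C$, of deformations of $E$. On these $s_{n+1}=s_nf(x)$ is identically zero.

Hence $\eta=\nabla s_{n+1}/p^*f$ is a regular section of $\mathcal T$. Now let $x\notin C$. Moving $y$ in $\PP$ changes neither $E'|_C=E|_C$ nor $s_{n+1}(E')=s_n(E)$. So $\eta$ annihilates $T_y\PP\otimes L_x^{-1}$. Similarly, for $\xi\in H^1(\g'L^{-1})$ with image $\bar\xi\in H^1(\g L^{-1})$, we have $\eta(\xi)=\nabla s_n(E)(\bar\xi)$.

By continuity, $\eta$ is a section of $\mathcal C_L$ on all of $\PP$, and it lifts the element $\nabla s_n(E)\in H^1(\g KL)$. This element is zero by Lemma \ref{lem:conormal}(2).
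\end{proof}

\begin{cor}\label{cor:span}
Let $E$ be a family of vector bundles satisfying \eqref{eq:type}, for any $n$, over a nonsingular variety $T$. Suppose that at some $t_0\in T$ the Kodaira--Spencer map $T_{t_0}T\to H^1(C,\g_{E_{t_0}}|_C)$ is surjective. Then the elements $\delta(E_t)$, $t\in T$, span the fiber of $\cS_k$ at $C$.
\end{cor}

\begin{proof}
Let $s$ be a linear form killing all of them. Shrink $T$ and apply elementary transforms at many general points off $C$. We may then assume that $n\gg0$, that $s_n$ vanishes on $T$, and that \eqref{eq:Art} holds. So $T$ maps to the open substack $\cM'\subset\cM(k,n)$ of sheaves that are locally free along $C$ and have $\Ext^2(E,EL^{-1})_0=0$.

Let $\mathcal B$ be the smooth stack of vector bundles on $C$ with determinant $D^k|_C$. The restriction $\cM'\to\mathcal B$ is smooth, its relative tangent vectors are given by $\Ext^1(E,EL^{-1})_0$, and $\cL$ is pulled back from $\mathcal B$. By Proposition \ref{prop:ward} the relative derivative of $s_n$ vanishes on a dense open set, hence everywhere. So in local analytic charts $s_n$ is the pull-back of a section on $\mathcal B$. Since $T\to\mathcal B$ is smooth at $t_0$, that section is zero. As $\cM(k,n)$ is integral, $s_n=0$. Then $s=0$ by Proposition \ref{prop:inj}.
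\end{proof}

\section{Two-term resolutions and the finite generation of $\cS$}\label{s:two}

In this section $E_0$ is any vector bundle of rank $l\rho$ and determinant $D^l$, where $l\geq1$. For $i\geq1$ we put $P_i=E_0(-i)$ and fix a basis of the line $\lambda(P_i,w)$. We have $\chi(P_i\otimes w)=-i\beta$, where $\beta=l\rho\,(L\cdot\cO_X(1))$.

\begin{defn}
A \emph{type} is a pair of finite sums $P=\bigoplus P_i^{\oplus m_i}$ and $P'=\bigoplus P_i^{\oplus m'_i}$ with $\sum im_i=\sum im'_i$. Its \emph{degree} is $e=\sum(m'_i-m_i)$. It is \emph{admissible} if $e\geq3$ and, outside a closed subset of codimension at least two, every $\phi\in\Hom(P,P')$ is injective on all fibers.
\end{defn}

The set of $\phi$ that fail to be injective on some fiber is a closed cone. Its codimension is therefore at least that of its intersection with any linear subspace, for instance the subspace of matrices with entries in $\bigoplus_jH^0(\cO_X(j))$. Counting the conditions imposed at one point of $X$, we see that a type with $e\geq3$ is admissible if, for some $i_0$,
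\begin{equation}\label{eq:adm}
m_i=0\ \text{ for } i<i_0\qquad\text{and}\qquad m'_{i_0}\geq3+\sum m_i .
\end{equation}

For an admissible type, a general $\Cok\phi$ has rank $el\rho$ and determinant $D^{el}$. Our bases trivialize $\cL_{\Cok\phi}$. So $\delta(\Cok\phi)$ extends to a polynomial map
\[\delta:\Hom(P,P')\longrightarrow H^0(\cS_{el}(n)),\]
where $n$ is determined by the type. By continuity, $\delta(\phi)=\delta(\Cok\phi)$ whenever $\phi$ is injective with torsion-free cokernel.

Let $g$ and $h$ be automorphisms of $P'$ and $P$ that are block triangular, with diagonal blocks $g_i\in\GL_{m'_i}$ and $h_i\in\GL_{m_i}$. They give an isomorphism $\Cok\phi\simeq\Cok(g\phi h)$. Comparing the two trivializations of $\cL$, we get
\begin{equation}\label{eq:weight}
\delta(g\phi h)=\prod_i(\det g_i\det h_i)^{i\beta}\,\delta(\phi).
\end{equation}

It is essential that the integer $a$ in the next lemma does not depend on $m$.

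\begin{lem}\label{lem:dominant}
There is an integer $a\geq1$ such that the following holds for all $m\geq3$ and all $C\in|L|$. For a general $\phi\in\Hom(P_{2a}^{\oplus m},P_a^{\oplus2m})$, with cokernel $E$, the Kodaira--Spencer map to $H^1(C,\g_E|_C)$ is surjective.
\end{lem}

\begin{proof}
Put $\mathcal A=\cEnd(E_0)$. Choose $c_0\geq0$ such that $\mathcal A(c_0)$ is generated by sections $e_3,\dots,e_J$. Choose $c$ so large that $H^1(C,\mathcal A(c-c_0)|_C)=0$ for all $C\in|L|$, and that $H^1(X,\mathcal A(a)L^{-1})=0$ for $a=c_0+Jc$. Write $P=P_{2a}^{\oplus m}$ and $P'=P_a^{\oplus2m}$. Every homomorphism $P|_C\to P'|_C$ lifts to $X$, so from now on we work on $C$.

The Kodaira--Spencer map is the composite $\Hom(P,P')\to\Hom(P,E)\to\Ext^1(E,E)$. By Serre duality, the annihilator of its image consists of those $E\to E\otimes\omega_C$ that lift to $P'\to P'\otimes\omega_C$. It therefore suffices to show that, for general $\phi$, every solution of
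\begin{equation}\label{eq:higgs}
\psi'\phi=\phi\psi,\qquad\psi\in\Hom(P,P\otimes\omega_C),\quad\psi'\in\Hom(P',P'\otimes\omega_C),
\end{equation}
lies in $H^0(\omega_C)\cdot\id$. This is an open condition on $\phi$, so one example is enough.

Take $z_0,z_1\in H^0(\cO_X(1))$ which are not zero-divisors on $C$ and have no common zero there. Let $S$ and $S'$ generate the algebra of $m\times m$ matrices, and let $I$ be the identity matrix. Put $\phi=\sum_{j=0}^Jz_0^{jc}z_1^{(J-j)c}\phi_j$, where
\[
\phi_0=z_0^{c_0}\binom I0,\quad\phi_1=z_0^{c_0}\binom0I,\quad\phi_2=z_0^{c_0}\binom S{S'},\quad\phi_j=\binom{e_jI}0\ \ (j\geq3).
\]
For a solution of \eqref{eq:higgs} set $\Psi_j=\psi'\phi_j-\phi_j\psi$, so that $\sum z_0^{jc}z_1^{(J-j)c}\Psi_j=0$. Then $\Psi_0$ is divisible by $z_0^c$. Since $H^0(C,\mathcal A(c_0-c)\otimes\omega_C)=0$, we get $\Psi_0=0$. Dividing by $z_0^c$ and repeating, we get $\Psi_j=0$ for all $j$.

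The cases $j=0,1$ give $\psi'=\psi\oplus\psi$. The case $j=2$ gives $\psi=\psi_0I$ with $\psi_0\in H^0(\mathcal A\otimes\omega_C)$. The remaining cases show that $\psi_0$ is central.
\end{proof}

\begin{prop}\label{prop:fg}
\begin{enumerate}
\item Let $a$ be as in Lemma \ref{lem:dominant} and $m\geq3$. The sections $\delta(\phi)$, for $\phi\in\Hom(P_{2a}^{\oplus m},P_a^{\oplus2m})$, generate the corresponding twist of $\cS_{ml}$.
\item $\cS$ is a finitely generated $\cO_{|L|}$-algebra.
\end{enumerate}
\end{prop}

\begin{proof}
The type in (1) is admissible by \eqref{eq:adm}. So (1) follows from Lemma \ref{lem:dominant}, Corollary \ref{cor:span} and Nakayama's lemma.

For (2) take $E_0=E_*$. Let $R_k$ be the space of polynomials of weight $(k,2k)$ on $\Hom(\CC^{2a\beta},\CC^{a\beta})\otimes\Hom(P_{2a},P_a)^\vee$. The ring of invariants $\bigoplus_kR_k$ is finitely generated, and hence so is $R=\CC\oplus\bigoplus_{k\geq3}R_k$. Let $U\subset|L|$ be an affine open set on which $\cO(1)$ is trivialized. By \eqref{eq:weight} and Fact \ref{fact:DW}, there is a linear map $R\to\cS(U)$ sending $\det W(\phi)$ to $\delta(\phi)$. It is multiplicative by \eqref{eq:delta}, and $R\otimes\cO(U)\to\cS(U)$ is surjective by (1).
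\end{proof}

Thus $Y=\Proj\cS$ is projective over $|L|$. By Lemma \ref{lem:enough} and \eqref{eq:delta}, the image of $\sigma$ has no base points on $N$. So $\sigma$ defines a morphism
\[\iota:N\longrightarrow Y\]
over $|L|$. We shall construct its inverse locally on $Y$.

\section{One-dimensional sheaves attached to points of $\Proj\cS$}\label{s:mor}

Fix a closed point $y_0\in Y$, lying over $C_0\in|L|$. Evaluations at good sheaves span $V(l,n)^\vee$ for $n\gg0$. So for some $l\geq3$ there is a good sheaf $E_0$, of rank $r_0=l\rho$, such that $t=\delta(E_0)$ does not vanish at $y_0$. We apply the notation of Section \ref{s:two} to this $E_0$. As it is stable, $\Hom(P_i,P_j)$ is zero for $i<j$ and is $\CC$ for $i=j$.

Choose $z_0,z_1\in H^0(\cO_X(1))$ whose common zero set $Z$ is finite and disjoint from $C_0$. Choose an affine neighborhood $U\subset|L|$ of $C_0$ whose members avoid $Z$, together with a trivialization of $\cO(1)$ on $U$. Let
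\[Y_t=\Spec A,\qquad A=\cS(U)[t^{-1}]_0 .\]
Its inverse image $N_t=\iota^{-1}(Y_t)$ consists of the sheaves $F$ over $U$ with $H^*(E_0\otimes F)=0$.

Let $\kappa_i:P_i\to P_1^{\oplus i}$ be given by the monomials of degree $i-1$ in $z_0,z_1$. Its cokernel is torsion-free. On $\PP^1$ the analogous map has cokernel $\cO^{i-1}$, so $\Cok\kappa_i$ is a subsheaf of $E_0^{\oplus(i-1)}$ with quotient supported on $Z$. By \eqref{eq:deltaf},
\begin{equation}\label{eq:unit}
u_i:=\delta(\Cok\kappa_i)/t^{i-1}\in\cO(U)^\times\qquad(i\geq2).
\end{equation}

Let $\phi$ be of any type, of degree $e$. By \eqref{eq:adm} with $i_0=1$, the type of $\phi\oplus\kappa_2^{\oplus j}$ is admissible for $j\gg0$. We define
\[
d(\phi)=\delta(\phi\oplus\kappa_2^{\oplus j})\big/\bigl(u_2^{\,j}\,t^{e+j}\bigr)\in A .
\]
By \eqref{eq:delta} this is independent of $j$, and it equals $\delta(\phi)/t^e$ for admissible types. It is polynomial in $\phi$ and satisfies \eqref{eq:weight}. Moreover
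\begin{equation}\label{eq:d}
d(\phi\oplus\phi')=d(\phi)d(\phi'),\qquad d(\id_{P_i})=1,\qquad d(\kappa_i)=u_i .
\end{equation}
Here the second equality holds because adding an identity block does not change the cokernel.

The graded algebra $\Lambda=\bigoplus_{j\geq0}H^0(\cEnd(E_0)(j))$ is finite over the homogeneous coordinate ring of $X$, so it is finitely presented. Fix an integer $q\geq2a$ larger than the degrees of its generators and relations, where $a$ is given by Lemma \ref{lem:dominant}. From now on only $P_1,\dots,P_q$ are used.

Put $W_i=\CC^{i\beta}$ and $G=\prod_{i\leq q}\GL(W_i)$. Let $R'$ be the affine space of all collections $W$ of linear maps $\Hom(P_i,P_j)\to\Hom(W_i,W_j)$ with $W(\id)=\id$. Let $R\subset R'$ be the closed subscheme defined by
\begin{equation}\label{eq:rel}
W(\alpha')W(\alpha)=W(\alpha'\alpha)
\end{equation}
for all composable $\alpha$ and $\alpha'$. For $\phi$ of any type, $W(\phi)$ is a square matrix and $\det W(\phi)$ is a semi-invariant of $G$.

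\begin{lem}\label{lem:tau}
There is a ring homomorphism $\tau$ from the ring of semi-invariants of $R$ to $A$ with $\tau(\det W(\phi))=d(\phi)$ for all $\phi$. These determinants span the ring.
\end{lem}

\begin{proof}
We first work on $R'$. Let $R''\supset R'$ be the space obtained by dropping the condition $W(\id)=\id$. It is the space of Fact \ref{fact:DW} for $H_{ij}=\Hom(P_i,P_j)$, with an action of $G\times G$. Its open subset where all $W(\id_{P_i})$ are invertible is isomorphic to $G\times R'$.

Hence the semi-invariants of $R'$ of a given character are the direct limit of the spaces of polynomials of weight $(m,m')$ on $R''$. Here $m'-m$ is fixed, and the transition maps are multiplication by the $\det W(\id_{P_i})$. Fact \ref{fact:DW} and \eqref{eq:weight} define $\tau$ on each of these spaces. By \eqref{eq:d} the definitions are compatible and multiplicative. The same description shows that the determinants span.

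It remains to show that $\tau$ kills the semi-invariants in the ideal of $R$. Fix $\alpha:P_i\to P_j$ and $\alpha':P_j\to P_h$, and put $\Omega=W(\alpha')W(\alpha)-W(\alpha'\alpha)$. Since $G$ is reductive, it is enough to treat functions $\Phi(W,\Omega)$, where $\Phi$ is a semi-invariant on $R'\times\Hom(W_i,W_h)$ that is linear in the second variable. Apply the spanning statement with $H_{ih}$ enlarged by one dimension. It shows that $\Phi(W,\Omega)$ is a linear combination of functions
\[
\frac{d}{d\epsilon}\Big|_{\epsilon=0}\det\bigl(W(\phi)+\epsilon\,vv'\otimes\Omega\bigr),
\]
with $v$ a column vector of length $m'_h$ and $v'$ a row vector of length $m_i$. Following Higman's linearization trick, consider
\[
\phi_\epsilon=\begin{pmatrix}\phi-\epsilon\,vv'\otimes\alpha'\alpha&-\epsilon\,v\otimes\alpha'\\ v'\otimes\alpha&\id\end{pmatrix}:P\oplus P_j\longrightarrow P'\oplus P_j .
\]
Taking the Schur complement gives $\det W(\phi_\epsilon)=\det(W(\phi)+\epsilon\,vv'\otimes\Omega)$. On the other hand, as a homomorphism of sheaves $\phi_\epsilon$ is carried to $\phi\oplus\id$ by unipotent row and column operations. So $d(\phi_\epsilon)=d(\phi)$ does not depend on $\epsilon$, and $\tau$ kills the derivative.
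\end{proof}

Let $R^\circ\subset R$ be the affine open subscheme where all $W(\kappa_i)$ are invertible. Let $\cN'$ be the stack of one-dimensional sheaves $F$ such that
\[
H^*(E_0\otimes F)=0,\qquad c_1(F)\cdot\cO_X(1)=L\cdot\cO_X(1),\qquad\operatorname{Supp}F\cap Z=\emptyset .
\]
Such a sheaf is semistable, because $H^0(E_0\otimes F')=0$ for all $F'\subset F$. The conditions are open and invariant under $S$-equivalence. So the moduli scheme $N'$ of $\cN'$ is open in Simpson's moduli scheme, and
\[N_t=N'\times_{\Hilb(X)}U.\]

\begin{lem}\label{lem:modules}
The assignment $W_i=H^1(P_i\otimes F)$ gives an isomorphism $\cN'\simeq[R^\circ/G]$. In particular $N'=\Spec\cO(R^\circ)^G$.
\end{lem}

\begin{proof}
We work with flat families over an affine base. For $F$ in $\cN'$ put $\mathcal G=\cExt^1(E_0\otimes F,K)$. It is a right $\cEnd(E_0)$-module without cohomology, and $H^0(\mathcal G(i))=H^1(P_i\otimes F)^\vee$. By duality and Morita equivalence, $\mathcal G$ and $F$ determine each other.

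The support of $\mathcal G$ is finite over $\PP^1$ by $(z_0:z_1)$. The direct image of $\mathcal G$ has no cohomology, so it is $W_1^\vee\otimes\cO(-1)$. Thus $Q=\bigoplus_iH^0(\mathcal G(i))$ is a graded $\Lambda$-module which, over $\CC[z_0,z_1]$, equals $W_1^\vee\otimes\CC[z_0,z_1]$ with $W_1^\vee$ in degree one. Conversely, let $Q$ be such a module, with $W_1$ locally free of rank $\beta$. The associated sheaf on $X$ has support disjoint from $Z$ and direct image $W_1^\vee\otimes\cO(-1)$. So it is flat with pure fibers, and it comes from a member of $\cN'$.

It remains to see that such a $Q$ is equivalent to its part in degrees at most $q$. A point of $R^\circ$ gives $W_i^\vee=W_1^\vee\otimes\CC[z_0,z_1]_{i-1}$ for $i\leq q$. Let $\alpha\in\Lambda$ have degree less than $q$. Its action on $W_1^\vee$ extends uniquely to a $\CC[z_0,z_1]$-linear endomorphism of $W_1^\vee\otimes\CC[z_0,z_1]$. Since $z_0$ and $z_1$ are central, this agrees with the given action in degrees at most $q$. These endomorphisms therefore satisfy all relations of degree less than $q$, and they define a $\Lambda$-module.
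\end{proof}

By \eqref{eq:unit} and \eqref{eq:d}, $\tau$ sends each $\det W(\kappa_i)$ to a unit. So it extends to the semi-invariants of $R^\circ$. Restricting it to the invariants, we obtain a morphism
\[\gamma:Y_t\longrightarrow N'.\]

\section{$\iota:N\to\Proj\cS$ is an isomorphism}\label{s:iso}

There are now two relative effective divisors in $X\times Y_t$. One is the divisor $C$ coming from $Y_t\to U$. The other is the divisor $C'$ coming from $\gamma$ and the Fitting support.

\begin{lem}\label{lem:support}
$C=C'$. Hence $\gamma$ factors through a morphism $Y_t\to N_t$ over $U$.
\end{lem}

\begin{proof}
Let $\Xi\subset H^0(\cO_X(1))^{\oplus2}$ be the open set of pairs $g$ whose common zero scheme $Z_g$ is finite and reduced. The universal family $\mathcal Z\subset\Xi\times X$ is finite and \'etale over $\Xi$, and smooth over $X$. A pair $g$ gives $\phi_g:P_2\to P_1^{\oplus2}$, with cokernel $E_0\otimes I_{Z_g}$. It has the same type as $\kappa_2$, and
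\[
\gamma^*\bigl(\det W(\phi_g)/\det W(\kappa_2)\bigr)=d(\phi_g)/u_2 .
\]
Let $h$ and $h'$ be local equations of $C$ and $C'$. By \eqref{eq:deltaf}, the right side is $\prod_{x\in Z_g}h(x)^{r_0}$ up to a unit on $\Xi\times Y_t$. For $F$ in $\cN'$ we have
\[\RG(E_0\otimes I_{Z_g}\otimes^{\mathbf L}F)=\RG(E_0\otimes\cO_{Z_g}\otimes^{\mathbf L}F)[-1].\]
So the left side is $\prod_{x\in Z_g}h'(x)^{r_0}$ up to a unit.

It suffices to prove $C=C'$ over a local Artinian subscheme $S\subset Y_t$. Given $x\in X$, choose $g$ such that $x\in Z_g$ and no other point of $Z_g$ lies on $C_S\cup C'_S$. Then $h^{r_0}$ and $h'^{r_0}$ generate the same ideal on $\mathcal Z\times S$ near $(g,x)$. By flatness they generate the same ideal in $\cO_{X,x}\otimes\cO_S$.

We conclude by induction on the length of $S$. For a point, $(h)=(h')$ by unique factorization. For the inductive step we may assume $h'=h+\epsilon v$, with $\epsilon$ in the socle of $\cO_S$. Then $r_0\epsilon vh^{r_0-1}\in(h^{r_0})$. Since $h$ is not a zero-divisor, $\epsilon v\in(h)$. Thus $(h')\subset(h)$, and equality holds by symmetry.
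\end{proof}

\begin{prop}\label{prop:iso}
$\iota:N_t\to Y_t$ and $\gamma:Y_t\to N_t$ are inverse to each other.
\end{prop}

\begin{proof}
The characters of the $\det W(\kappa_i)$, $2\leq i\leq q$, form a basis of the characters of $G$ that are trivial on the scalars. So for every $\phi$ there are unique integers $e_i$ such that
\[\Delta_\phi=\det W(\phi)\prod_i\det W(\kappa_i)^{e_i}\]
is invariant. The $\Delta_\phi$ span $\cO(N')$, and $\gamma^*\Delta_\phi=d(\phi)\prod u_i^{e_i}$. By Proposition \ref{prop:fg}(1) and the inequality $q\geq2a$, the $d(\phi)$ generate $A$ as an $\cO(U)$-module. Hence $\gamma^*:\cO(N_t)\to A$ is surjective.

It is now enough to show that $\iota^*\gamma^*\Delta_\phi=\Delta_\phi$. Put $R_t=R^\circ\times_{N'}N_t$, and let $\phi$ vary in an admissible type. Both $\iota^*d(\phi)$ and $\det W(\phi)$ express the section $\theta(\Cok\phi,F)$, in two trivializations of $\lambda(\Cok\phi,F)$. The first comes from Lemma \ref{lem:split}, our basis of $\cL$ and $\sigma(t)$. The second comes from the bases of the $W_i$.

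The ratio $\varepsilon$ of the two trivializations is a unit, defined for $\phi$ outside codimension two. So it is a polynomial in $\phi$ with coefficients in $\cO(R_t)$. The two trivializations change by the same character when $\phi$ is scaled, so $\varepsilon$ is homogeneous of degree zero. Therefore
\[\iota^*d(\phi)=\varepsilon\det W(\phi),\]
where $\varepsilon\in\cO(R_t)^\times$ depends only on the type.

By Lemma \ref{lem:split}, $\varepsilon$ is multiplicative for direct sums. It is also unchanged by adding identity blocks. So it defines a homomorphism on the group of characters $m'-m$. By \eqref{eq:d} the displayed formula then holds for all types. As $\Delta_\phi$ has trivial character, $\iota^*\gamma^*\Delta_\phi=\Delta_\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The open sets $Y_t$ cover $Y$, since $y_0$ was arbitrary. So $\iota$ is an isomorphism by Proposition \ref{prop:iso}, which proves (2).

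By Lemma \ref{lem:enough}, near each point of $N$ there are nonvanishing homogeneous sections of $\cS$ whose degrees have greatest common divisor one. A Laurent monomial of degree $k$ in them generates $\cO_Y(k)$, and $\sigma$ sends it to a generator of $\Theta^k$. Hence $\sigma$ identifies $\cO_Y(k)$ with $\Theta^k$ for every $k$.

Since $\cS$ is finitely generated, the natural map from $\cS_k$ to the direct image of $\cO_Y(k)$ is bijective for all $k\geq k_0$, for some $k_0$. Thus
\begin{equation}\label{eq:final}
\sigma:\cS_k\longrightarrow\pi_*\Theta^k
\end{equation}
is an isomorphism for $k\geq k_0$. Twist by $\cO(n)$ and take global sections. By \eqref{eq:serre} the resulting map is $\SD$ for $n\gg0$, which proves (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
We have just seen that $\Theta$ is $\pi$-ample. So for $k\gg0$ and then $n\gg0$, the sheaf $\Theta^k(n)$ has no higher cohomology. In the same range both $\Theta^k(n)$ and its product with the nilradical of $\cO_N$ are globally generated. The first two assertions follow. For the last, $\SD$ identifies the annihilator of the sections $\theta(\,\cdot\,,F)$ with the space of sections of $\Theta^k(n)$ vanishing on $N_{\mathrm{red}}$.
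\end{proof}

\begin{rem}
The rank has to be large only in the last step, where we pass from $\Proj\cS$ back to its graded pieces. For a given $k\geq3$, strange duality holds for all large $n$ exactly when \eqref{eq:final} is an isomorphism. We do not know whether this is so for every $k$.
\end{rem}

\end{document}
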